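\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}[theo]{Question}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\td}{{\rm td}}
\begin{document}
\title{On the Chern numbers of compact\\ hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper shows that the Chern numbers of a hyper-K\"ahler manifold are bounded in terms of its dimension alone. By a hyper-K\"ahler manifold we mean a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega_X^2)$ is generated by a symplectic form. We denote its complex dimension by $2n$. The odd Chern classes of $X$ vanish in rational cohomology, so its Chern numbers are indexed by the partitions of $n$. For any partition $\nu=(\nu_1,\ldots,\nu_r)$ we put
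$$c_{2\nu}=c_{2\nu_1}(T_X)\cdots c_{2\nu_r}(T_X),\qquad \nu!=\nu_1!\cdots\nu_r!.$$

One expects only finitely many deformation classes of hyper-K\"ahler manifolds in each dimension (see \cite{beaulist}). For $n=2$, Guan obtained in \cite{guan} the following evidence.

\begin{theo}\label{guantheo} (Guan) The Betti numbers of hyper-K\"ahler fourfolds take only finitely many values.
\end{theo}

The same is then true of their Chern numbers, since $\int_Xc_4$ is the topological Euler characteristic and $\int_X(3c_2^2-c_4)=2160$. Guan's argument is special to dimension $4$, and leaves open the numerical form of the finiteness problem:

\begin{ques}\label{ques1} For given $n$, do the Chern numbers of hyper-K\"ahler manifolds of dimension $2n$ take only finitely many values?
\end{ques}

A second problem concerns the signs of these numbers. It was raised in \cite{nieper} and taken up in \cite{OSV} and \cite{BS}.

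\begin{ques}\label{ques2} (Nieper-Wi{\ss}kirchen) Are all the Chern numbers $\int_Xc_{2\nu}$ of a hyper-K\"ahler manifold positive?
\end{ques}

Our main result answers Question \ref{ques1}, with an explicit bound.

\begin{theo}\label{maintheo} Let $X$ be a hyper-K\"ahler manifold of dimension $2n$. For every partition $\nu$ of $n$,
$$\Big|\int_Xc_{2\nu}\Big|\leq\frac{(13n)^{3n}}{\nu!}.$$
Consequently, hyper-K\"ahler manifolds of a given dimension belong to finitely many complex cobordism classes.
\end{theo}

In particular, in each dimension there are finitely many possibilities for the topological Euler characteristic, the signature and the numbers $\chi(X,\Omega_X^p)$. If $X$ has no cohomology in odd degree, the sum of its Betti numbers is at most $(13n)^{3n}/n!$, so such manifolds have finitely many Hodge diamonds.

The same method answers Question \ref{ques2} for the monomial $c_2^n$.

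\begin{theo}\label{postheo} Let $X$ be a hyper-K\"ahler manifold of dimension $2n$, let $\omega$ be a K\"ahler class, and let $1\leq k\leq n$.

1) One has $\int_Xc_2^k\,\omega^{2n-2k}>0$. In particular, $\int_Xc_2^n>0$.

2) The Segre classes, defined by $\sum_is_i=c(T_X)^{-1}$, satisfy $(-1)^k\int_Xs_{2k}\,\omega^{2n-2k}\geq0$.
\end{theo}

In low dimension the constant of Theorem \ref{maintheo} can be much improved. We work out the first case not covered by Theorem \ref{guantheo}.

\begin{theo}\label{sixtheo} Every hyper-K\"ahler sixfold satisfies
$$-17920\leq\chi_{top}(X)\leq80640,\qquad 14025\leq\int_Xc_2^3\leq80640.$$
\end{theo}

We do not determine the signs of the other Chern monomials, and we do not bound the Betti numbers when there is cohomology in odd degree.

Earlier finiteness theorems in arbitrary dimension give finitely many deformation classes, under an additional hypothesis. Huybrechts \cite{huy} fixes the group $H^2(X,\mathbb{Z})$ with its suitably normalized quadratic form. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} treat the manifolds which admit a Lagrangian fibration. By way of the hyper-K\"ahler SYZ conjecture, this reaches all manifolds with $b_2\geq5$. It gives no explicit bound, and it cannot apply when the Beauville--Bogomolov form is anisotropic. Theorem \ref{maintheo} needs no hypothesis on $H^2(X)$.

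The unconditional results closest to ours concern the Todd class. Hitchin and Sawon \cite{HS} proved that $\int_X\td^{1/2}>0$. Jiang \cite{jiang} proved that this number is less than $1$ for $n>1$, and that $\int_X\td_{2k}\,\omega^{2n-2k}>0$ for all $k\leq n$. Both papers use Rozansky--Witten theory, which plays no role here; Jiang's last inequality is a by-product of our proof. Part 1) of Theorem \ref{postheo} is classical for $k=1$, and follows from the Hodge--Riemann relations for $k=2$ (see \cite{BS}).

Our proof collects all the Chern numbers of $X$ in one polynomial $W$ on the Lie algebra of $Sp(n)$. This polynomial is nonnegative, because the curvature forms of $X$ are of type $(1,1)$ for every complex structure of the twistor family. This is the property on which Verbitsky's theory of hyperholomorphic bundles \cite{verb} is based. The construction of $W$ is analogous to that of positive characteristic forms of a Griffiths positive bundle by push-forward from flag bundles \cite{guler}, \cite{DF}. We then write the Todd class as the Laplace transform of a probability measure. This is a form of L\'evy's area formula \cite{levy}, which was used in index theory by Bismut \cite{bismut}. The mean value of $W$ for this measure is $\chi(X,\mathcal{O}_X)=n+1$, and together with $W\geq0$ this bounds the coefficients of $W$.

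Section 1 contains the construction of $W$ and the proof of Theorem \ref{postheo}. Theorem \ref{maintheo} is proved in section 2. In section 3 we compute $W$ in terms of Schur polynomials and deduce Theorem \ref{sixtheo}.

\section{Case of the powers of the second Chern class}

Let $X$ be a hyper-K\"ahler manifold of dimension $2n$, with a K\"ahler class. This class contains the K\"ahler form $\omega$ of a Ricci-flat metric $g$, whose holonomy group is the compact group $G=Sp(n)$ (see \cite{beauville}). Thus, besides its complex structure $I$, the manifold $X$ has a parallel orthogonal complex structure $J$ with $IJ=-JI$. We also recall from \cite{beauville} that
\begin{equation}\label{chi}
\int_X\td_{2n}=\chi(X,\mathcal{O}_X)=n+1.
\end{equation}

We view $G$ as a subgroup of $U(2n)$, and put
$$\p=\sqrt{-1}\,{\rm Lie}\,G.$$
This is a real vector space of Hermitian matrices, of dimension $d=2n^2+n$, on which $G$ acts by conjugation. We denote the eigenvalues of $T\in\p$ by $\pm t_1,\ldots,\pm t_n$, and we use the invariant scalar product
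$$\langle M,T\rangle=\frac12{\rm tr}(MT),\qquad |T|^2=t_1^2+\cdots+t_n^2.$$
The $G$-invariant polynomials on $\p$ are the symmetric polynomials in $t^2=(t_1^2,\ldots,t_n^2)$. We write $e_j$ for the elementary symmetric polynomials.

The space of real homogeneous polynomials of a given degree on $\p$ has a scalar product, given in orthonormal coordinates by
$$(P,Q)=P(\partial)Q=\sum_\alpha\alpha!\,p_\alpha q_\alpha,$$
where $p_\alpha,\,q_\alpha$ are the coefficients of $P,\,Q$. We denote the corresponding norm by $\|\cdot\|$. By Taylor's formula, if $P$ is homogeneous of degree $D$ and $M\in\p$,
\begin{equation}\label{reprod}
\Big(P,\frac{\langle M,\cdot\rangle^D}{D!}\Big)=P(M).
\end{equation}

Let $R$ be the curvature of $g$. In a local $G$-frame of $T_X$, the form $\Theta=\frac{\sqrt{-1}}{2\pi}R$ is a $2$-form with values in $\p$. Its coordinates are real $2$-forms, which commute with each other, so any polynomial on $\p$ can be evaluated at $\Theta$. For an invariant homogeneous polynomial $P$ of degree $2k$, we put
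$$[P]=(-1)^kP(\Theta).$$
This is a closed $4k$-form on $X$, and the map $P\mapsto[P]$ is multiplicative. We extend it degree by degree to invariant power series. By Chern--Weil theory, $\det(1+\Theta)$ represents $c(T_X)$. Since $\det(1+T)=\prod_j(1-t_j^2)$, we have in cohomology
\begin{equation}\label{dictionary}
c_{2k}=[e_k(t^2)],\qquad \sum_k(-1)^ks_{2k}=\Big[\prod_j\frac1{1-t_j^2}\Big],\qquad \td=[\tau],
\end{equation}
where
$$\tau(T)=\prod_{j=1}^n\Big(\frac{t_j/2}{\sin(t_j/2)}\Big)^2.$$

Let $du$ be the Haar measure of mass $1$ on $G$. For $1\leq k\leq n$ and $M,\,T\in\p$, put
$$O_{k,M}(T)=\frac1{(2k)!}\int_G\langle uMu^{-1},T\rangle^{2k}\,du.$$
This is an invariant homogeneous polynomial of degree $2k$ in each of the variables $M$ and $T$. We define
\begin{equation}\label{defW}
W_k(M)=\int_X[O_{k,M}]\wedge\omega^{2n-2k}.
\end{equation}
The polynomial $W$ of the introduction is $W_n$. All our results rest on the following properties.

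\begin{prop}\label{propW} For $1\leq k\leq n$, the homogeneous polynomial $W_k$ of degree $2k$ on $\p$ satisfies:
\begin{enumerate}
\item[(a)] $\int_X[P]\wedge\omega^{2n-2k}=(P,W_k)$ for every invariant homogeneous polynomial $P$ of degree $2k$;
\item[(b)] $W_k(M)\geq0$ for every $M\in\p$;
\item[(c)] $W_k\not=0$.
\end{enumerate}
\end{prop}

The sign in (b) comes from a lemma of linear algebra, which we apply to the tangent spaces of $X$.

\begin{lemm}\label{lemmlin} Let $A$ be a real alternating $2$-form on a tangent space of $X$, such that
$$A(Ix,Iy)=A(Jx,Jy)=A(x,y)$$
for all $x,\,y$. Then there are real numbers $b_1,\ldots,b_n$ such that, for $1\leq k\leq n$,
$$(-1)^k\binom{2n}{2k}A^{2k}\wedge\omega^{2n-2k}=e_k(b_1^2,\ldots,b_n^2)\,\omega^{2n}.$$
\end{lemm}

We first deduce the proposition from the lemma.

\vspace{0.3cm}

{\bf Proof of Proposition \ref{propW}.} Let $P$ be invariant and homogeneous of degree $2k$. By (\ref{reprod}), the scalar product of $P$ with the polynomial $M\mapsto O_{k,M}(T)$ is
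$$\int_GP(u^{-1}Tu)\,du=P(T).$$
This is an identity between polynomials in $T$. We substitute $\Theta$ for $T$, multiply by $(-1)^k\omega^{2n-2k}$ and integrate over $X$. This gives (a).

For tangent vectors $v,\,w$ at a point of $X$, the endomorphism $R(v,w)$ commutes with $I$ and $J$, because they are parallel. By the symmetry
$$g(R(x,y)v,w)=g(R(v,w)x,y)$$
of the Riemann tensor, the $2$-form $(x,y)\mapsto g(R(x,y)v,w)$ satisfies the hypothesis of Lemma \ref{lemmlin}. For every $M\in\p$, the $2$-form $\langle M,\Theta\rangle$ is a real linear combination of such forms, so it satisfies the hypothesis too. Hence
\begin{equation}\label{integrand}
(-1)^k\langle uMu^{-1},\Theta\rangle^{2k}\wedge\omega^{2n-2k}
\end{equation}
is a nonnegative multiple of $\omega^{2n}$, at every point and for every $u\in G$. Up to the factor $1/(2k)!$, the integrand in (\ref{defW}) is the average of (\ref{integrand}) over $G$. This proves (b).

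By (a) and (\ref{chi}), the polynomial $W_n$ is not zero. So there are a point of $X$, a frame at this point and an element $M\in\p$ such that $\langle M,\Theta\rangle^{2n}\not=0$. The numbers $b_j$ attached to the form $\langle M,\Theta\rangle$ are then all nonzero. Therefore, for every $k$, the form (\ref{integrand}) is strictly positive at this point for $u=1$. Since it is continuous and nonnegative, we get $W_k(M)>0$, which proves (c).
\cqfd

{\bf Proof of Lemma \ref{lemmlin}.} The form $A$ is real and of type $(1,1)$ for $I$. Thus $A(x,y)=\omega(Bx,y)$ for an endomorphism $B$ which is $I$-linear and Hermitian, and
$$(\omega+zA)^{2n}={\det}_{\mathbb{C}}(1+zB)\,\omega^{2n}.$$
Since $J$ is orthogonal and anticommutes with $I$, we have $\omega(Jx,Jy)=-\omega(x,y)$. The invariance of $A$ under $J$ therefore gives $BJ=-JB$. So $J$ exchanges the eigenspaces of $B$ for opposite eigenvalues, and the $2n$ eigenvalues of $B$ can be written $\pm b_1,\ldots,\pm b_n$. It follows that
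$$(\omega+zA)^{2n}=\prod_{j=1}^n(1-z^2b_j^2)\,\omega^{2n},$$
and we compare the coefficients of $z^{2k}$.
\cqfd

We shall integrate $W_k$ against probability measures on $\p$, and it is convenient to use the language of random variables. Let $Y$ be a random vector in $\p$ whose moments are all finite. Its Laplace transform is the power series
$$L_Y(T)=\E\,e^{\langle Y,T\rangle}=\sum_{D\geq0}\frac{\E\,\langle Y,T\rangle^D}{D!}.$$
We denote by $L^{(D)}$ the homogeneous part of degree $D$ of a power series $L$. Formula (\ref{reprod}) gives, for any homogeneous polynomial $Q$ of degree $D$,
\begin{equation}\label{mean}
(L_Y^{(D)},Q)=\E\,Q(Y).
\end{equation}

Two examples will be used. The first is the standard Gaussian vector $\Gamma$ of the Euclidean space $\p$, for which
\begin{equation}\label{gauss}
L_\Gamma(T)=e^{|T|^2/2}.
\end{equation}
For the second, let $v\in\mathbb{C}^{2n}$ be the Gaussian vector with density $\pi^{-2n}e^{-v^*v}$, and define $\Xi\in\p$ by
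$$\langle\Xi,T\rangle=v^*Tv\qquad\hbox{for all }T\in\p.$$
The coordinates of $\Xi$ are quadratic forms in the real and imaginary parts of $v$. Diagonalizing $T$, we find
\begin{equation}\label{wishart}
L_\Xi(T)=\frac1{\det(1-T)}=\prod_{j=1}^n\frac1{1-t_j^2}.
\end{equation}

{\bf Proof of Theorem \ref{postheo}.} By (\ref{dictionary}), the class $c_2^k$ corresponds to the polynomial $|T|^{2k}$, which is $2^kk!\,L_\Gamma^{(2k)}$ by (\ref{gauss}). Proposition \ref{propW} (a) and formula (\ref{mean}) give
$$\int_Xc_2^k\,\omega^{2n-2k}=2^kk!\;\E\,W_k(\Gamma).$$
The polynomial $W_k$ is nonnegative and not zero, and the density of $\Gamma$ is everywhere positive. Hence this number is positive, which is 1). In the same way, (\ref{dictionary}) and (\ref{wishart}) give
$$(-1)^k\int_Xs_{2k}\,\omega^{2n-2k}=\E\,W_k(\Xi)\geq0,$$
which is 2).
\cqfd

\section{Case of arbitrary Chern monomials}

We keep the notation of section 1. Theorem \ref{maintheo} is the case of top degree of the following statement, according to which the Todd class controls all the Chern monomials.

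\begin{theo}\label{theotodd} Let $1\leq k\leq n$. For every partition $\nu$ of $k$,
$$\Big|\int_Xc_{2\nu}\,\omega^{2n-2k}\Big|\leq\frac{K(n,k)}{\nu!}\int_X\td_{2k}\,\omega^{2n-2k},$$
where
$$K(n,k)=81^k\,(2n^2+n+2k-1)^k\,\frac{(3k+\frac32)^{k+1}}{2^{k+\frac12}}.$$
\end{theo}

The proof uses two estimates for polynomials on $\p$, in which $X$ no longer appears.

\begin{prop}\label{propnorm} Let $Q$ be a homogeneous polynomial of degree $2k$ on $\p$ which takes only nonnegative values. Then
$$\|Q\|\leq81^k\,\frac{(3k+\frac32)^{k+1}}{2^{k+\frac12}}\;(\tau^{(2k)},Q).$$
\end{prop}

\begin{lemm}\label{lemmchern} For a partition $\nu$ of $k$, the polynomial $P_\nu=\prod_ie_{\nu_i}(t^2)$ satisfies
$$\|P_\nu\|\leq\frac{(2n^2+n+2k-1)^k}{\nu!}.$$
\end{lemm}

Before proving these estimates, we explain how the theorems follow from them.

\vspace{0.3cm}

{\bf Proof of Theorem \ref{theotodd}.} By (\ref{dictionary}) and Proposition \ref{propW} (a),
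$$\int_Xc_{2\nu}\,\omega^{2n-2k}=(P_\nu,W_k),\qquad\int_X\td_{2k}\,\omega^{2n-2k}=(\tau^{(2k)},W_k).$$
We have $|(P_\nu,W_k)|\leq\|P_\nu\|\,\|W_k\|$. The first factor is bounded by Lemma \ref{lemmchern}. The second is bounded by Proposition \ref{propnorm}, which applies because of Proposition \ref{propW} (b).
\cqfd

{\bf Proof of Theorem \ref{maintheo}.} For $n=1$, the manifold $X$ is a $K3$ surface and $\int_Xc_2=24$. Let $n\geq2$. By Theorem \ref{theotodd} and (\ref{chi}),
$$\nu!\,\Big|\int_Xc_{2\nu}\Big|\leq(n+1)K(n,n)=\frac{(n+1)(3n+\frac32)}{\sqrt2}\,\Big(\frac{81}2\,(2n^2+3n-1)(3n+\tfrac32)\Big)^n.$$
For $n\geq2$ we have
$$2n^2+3n-1\leq\frac{13}4n^2,\qquad3n+\frac32\leq\frac{15}4n,\qquad\frac{(n+1)(3n+\frac32)}{\sqrt2}\leq4^n.$$
Since $4\cdot\frac{81}2\cdot\frac{13}4\cdot\frac{15}4<1975<13^3$, we obtain $(n+1)K(n,n)\leq(13n)^{3n}$.

The Chern numbers are integers, so they take finitely many values. By the theorem of Milnor and Novikov, they determine the complex cobordism class.
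\cqfd

We turn to the two estimates. Both use the following lower bound for a mean square. It amounts to keeping only the top term in Hoeffding's orthogonal decomposition \cite{hoeffding}.

\begin{lemm}\label{lemmtop} Let $Z_1,\ldots,Z_r$ be independent random vectors in $\p$, with finite moments, such that
$$\E\,\langle Z_i,T\rangle=0,\qquad\E\,\langle Z_i,T\rangle^2=\sigma_i\,|T|^2\qquad\hbox{for all }T\in\p.$$
Then every homogeneous polynomial $Q$ of degree $D$ on $\p$ satisfies
$$\E\,Q(Z_1+\cdots+Z_r)^2\geq D!\;e_D(\sigma_1,\ldots,\sigma_r)\,\|Q\|^2.$$
\end{lemm}

{\bf Proof.} Write $f=Q(Z_1+\cdots+Z_r)$ as a sum $\sum_\beta f_\beta$, where $\beta\in\mathbb{N}^r$, $\sum_i\beta_i=D$, and $f_\beta$ is homogeneous of degree $\beta_i$ in $Z_i$. When $\beta$ is the characteristic function of a subset $S=\{i_1,\ldots,i_D\}$, we write $f_S$ for $f_\beta$. In orthonormal coordinates on $\p$,
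$$f_S=\sum_{a_1,\ldots,a_D}(\partial_{a_1}\cdots\partial_{a_D}Q)\,Z_{i_1,a_1}\cdots Z_{i_D,a_D}.$$
By independence and the hypothesis on the covariances,
$$\E\,f_S^2=\prod_{i\in S}\sigma_i\sum_{a_1,\ldots,a_D}(\partial_{a_1}\cdots\partial_{a_D}Q)^2=\prod_{i\in S}\sigma_i\sum_\alpha\frac{D!}{\alpha!}(\alpha!\,q_\alpha)^2=D!\,\|Q\|^2\prod_{i\in S}\sigma_i.$$

Suppose that $\beta$ is not the characteristic function of $S$. Since $\sum_i\beta_i=D$ is the cardinality of $S$, there is an $i\in S$ with $\beta_i=0$. The product $f_\beta f_S$ is then linear in $Z_i$, which has mean zero and is independent of the other vectors. So $\E\,f_\beta f_S=0$.

Thus the $f_S$ are orthogonal to each other and to $f-\sum_Sf_S$. It follows that $\E\,f^2\geq\sum_S\E\,f_S^2$, which is the claim.
\cqfd

{\bf Proof of Lemma \ref{lemmchern}.} The Gaussian vector $\Gamma$ has the same law as the sum of $r$ independent copies of $\Gamma/\sqrt r$. We apply Lemma \ref{lemmtop} with $D=2k$ and $\sigma_i=1/r$. As $r$ tends to infinity, $D!\binom rDr^{-D}$ tends to $1$, and we get
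$$\|P_\nu\|^2\leq\E\,P_\nu(\Gamma)^2.$$
Now $0\leq e_j(t^2)\leq|T|^{2j}/j!$, so that $0\leq P_\nu(T)\leq|T|^{2k}/\nu!$. Finally, $|\Gamma|^2$ has the $\chi^2$ law with $d=2n^2+n$ degrees of freedom, whence
$$\E\,|\Gamma|^{4k}=\prod_{j=0}^{2k-1}(d+2j)\leq(d+2k-1)^{2k}$$
by the inequality of arithmetic and geometric means.
\cqfd

For Proposition \ref{propnorm} we also need to pass from the mean square to the mean. We use the following standard consequence of Nelson's hypercontractive inequality.

\begin{theo}\label{hyper} (\cite{nelson}; see \cite{janson}, Chapter 5) Let $f$ be a real polynomial of degree at most $m$ in finitely many independent real Gaussian variables. Then
$$\E\,f^4\leq9^m\,(\E\,f^2)^2.$$
\end{theo}

H\"older's inequality gives $\E\,f^2\leq(\E\,|f|)^{2/3}(\E\,f^4)^{1/3}$. Together with Theorem \ref{hyper}, this yields
\begin{equation}\label{L1L2}
(\E\,f^2)^{1/2}\leq3^m\,\E\,|f|.
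\end{equation}
The constant does not depend on the number of variables.

\vspace{0.3cm}

{\bf Proof of Proposition \ref{propnorm}.} Let $\Xi_1,\Xi_2,\ldots$ be independent copies of the random vector $\Xi$ of section 1. Put
$$a_{2m-1}=a_{2m}=\frac1{2\pi m}\quad(m\geq1),\qquad Y_r=\sum_{i=1}^ra_i\,\Xi_i.$$
By independence and (\ref{wishart}),
$$L_{Y_r}(T)=\prod_{j=1}^n\prod_{i=1}^r\frac1{1-a_i^2t_j^2}.$$
Euler's product
$$\frac{\sin(t/2)}{t/2}=\prod_{m\geq1}\Big(1-\frac{t^2}{4\pi^2m^2}\Big)$$
shows that $L_{Y_r}^{(2k)}$ tends to $\tau^{(2k)}$ as $r$ tends to infinity. By (\ref{mean}),
\begin{equation}\label{limit1}
\lim_{r\rightarrow\infty}\E\,Q(Y_r)=(\tau^{(2k)},Q).
\end{equation}

The random variable $f=Q(Y_r)$ is a polynomial of degree at most $4k$ in finitely many independent real Gaussian variables. Since $Q$ is nonnegative, $\E\,|f|=\E\,f$, and (\ref{L1L2}) gives
\begin{equation}\label{upper}
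(\E\,f^2)^{1/2}\leq81^k\;\E\,Q(Y_r).
\end{equation}

On the other hand, the terms of degree $1$ and $2$ in (\ref{wishart}) show that $\E\,\langle\Xi,T\rangle=0$ and $\E\,\langle\Xi,T\rangle^2=2|T|^2$. Lemma \ref{lemmtop} therefore applies to the vectors $a_i\Xi_i$, with $\sigma_i=2a_i^2$, and gives
\begin{equation}\label{lower}
\E\,f^2\geq(2k)!\;e_{2k}(\sigma_1,\ldots,\sigma_r)\,\|Q\|^2.
\end{equation}
Using Euler's product again, we find
$$\prod_{i\geq1}(1+\sigma_iz)=\Big(\frac{\sinh\sqrt{z/2}}{\sqrt{z/2}}\Big)^2=\frac{\cosh\sqrt{2z}-1}{z},$$
so that
\begin{equation}\label{limit2}
\lim_{r\rightarrow\infty}e_{2k}(\sigma_1,\ldots,\sigma_r)=\frac{2^{2k+1}}{(4k+2)!}.
\end{equation}

We combine (\ref{upper}) and (\ref{lower}), and pass to the limit by means of (\ref{limit1}) and (\ref{limit2}). The result is
$$\|Q\|\leq81^k\,\Big(\frac{(4k+2)!}{2^{2k+1}\,(2k)!}\Big)^{1/2}(\tau^{(2k)},Q).$$
The quotient $(4k+2)!/(2k)!$ is a product of $2k+2$ integers whose arithmetic mean is $3k+\frac32$. So it is at most $(3k+\frac32)^{2k+2}$. This proves Proposition \ref{propnorm}, and completes the proofs of Theorems \ref{theotodd} and \ref{maintheo}.
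\cqfd

\begin{rema} Theorem \ref{theotodd} for $\nu=(1,\ldots,1)$ and Theorem \ref{postheo} imply that $\int_X\td_{2k}\,\omega^{2n-2k}>0$ for $1\leq k\leq n$. This is the positivity theorem of Jiang \cite{jiang}.
\end{rema}

\begin{rema} The proof of Theorem \ref{theotodd} does not use Proposition \ref{propW} (c). It is therefore valid for any compact Riemannian manifold whose holonomy group is contained in $Sp(n)$. For the product of $n$ $K3$ surfaces one has $\int c_{2\nu}=24^nn!/\nu!$ and $\int\td_{2n}=2^n$. In this generality, $K(n,n)$ cannot be replaced by a constant smaller than $12^nn!$, so the order of growth $n\log n$ of $\log K(n,n)$ is optimal.
\end{rema}

\section{Case of hyper-K\"ahler sixfolds}

We begin by rewriting Proposition \ref{propW} (b) as an explicit family of inequalities, valid in any dimension. For a partition $\nu$ with at most $n$ parts, let $S_\nu$ be the Schur polynomial in $n$ variables, and let $\nu'$ be the conjugate partition. We complete $\nu$ by zeros, and put
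$$\Delta_\nu=\det\big(c_{2(\nu'_i-i+j)}(T_X)\big)_{1\leq i,j\leq\nu_1},\qquad\kappa_\nu=\prod_{j=1}^n\frac{(2\nu_j+2n-2j+1)!}{(2n-2j+1)!}.$$
By (\ref{dictionary}) and the dual Jacobi--Trudi formula, $\Delta_\nu$ is the class of $[S_\nu(t^2)]$.

\begin{prop}\label{propschur} Let $X$ be a hyper-K\"ahler manifold of dimension $2n$, let $\omega$ be a K\"ahler class, and let $1\leq k\leq n$. For all real numbers $y_1,\ldots,y_n\geq0$,
$$\sum_{|\nu|=k}\frac{S_\nu(y_1,\ldots,y_n)}{\kappa_\nu}\int_X\Delta_\nu\,\omega^{2n-2k}\geq0.$$
\end{prop}

{\bf Proof.} Let $M,\,T\in\p$ have eigenvalues $\pm\lambda_i$ and $\pm t_i$, where $\lambda_i^2=y_i$. Put
$$\varpi(t)=\prod_it_i\prod_{i<j}(t_i^2-t_j^2).$$
Up to a constant, this is the product of the positive roots of $G$. For the group $Sp(n)$, Harish-Chandra's formula (\cite{HC}, Theorem 2) states that
$$\varpi(\lambda)\,\varpi(t)\int_Ge^{\langle uMu^{-1},T\rangle}du=C\,\det\big(\sinh(\lambda_it_j)\big)_{1\leq i,j\leq n},$$
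where $C$ depends only on $n$. We expand $\sinh$ in a power series. By the Cauchy--Binet formula, the determinant is equal to
$$\sum_{m_1>\cdots>m_n\geq0}\frac{\det(\lambda_i^{2m_j+1})\,\det(t_i^{2m_j+1})}{\prod_j(2m_j+1)!}.$$
For $m_j=\nu_j+n-j$ we have $\det(t_i^{2m_j+1})=\varpi(t)\,S_\nu(t^2)$. The constant $C$ is determined by the value $1$ of the integral at $M=0$, and we obtain
$$\int_Ge^{\langle uMu^{-1},T\rangle}du=\sum_\nu\frac{S_\nu(y)\,S_\nu(t^2)}{\kappa_\nu}.$$
The part of degree $2k$ in $T$ of this series is $O_{k,M}(T)$. So the sum in the statement is $W_k(M)$, which is nonnegative by Proposition \ref{propW} (b).
\cqfd

{\bf Proof of Theorem \ref{sixtheo}.} We take $k=n=3$, and denote the three Chern numbers simply by $c_2^3,\,c_2c_4,\,c_6$. We have
$$\Delta_{(3)}=c_2^3-2c_2c_4+c_6,\qquad\Delta_{(2,1)}=c_2c_4-c_6,\qquad\Delta_{(1,1,1)}=c_6,$$
$$\kappa_{(3)}=332640,\qquad\kappa_{(2,1)}=60480,\qquad\kappa_{(1,1,1)}=5040.$$
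After multiplication by $665280$, the inequality of Proposition \ref{propschur} becomes
$$2\,S_{(3)}(y)\,\Delta_{(3)}+11\,S_{(2,1)}(y)\,\Delta_{(2,1)}+132\,S_{(1,1,1)}(y)\,\Delta_{(1,1,1)}\geq0.$$
At the points $y=(1,0,0)$, $(1,1,0)$ and $(1,1,1)$, the triple $(S_{(3)},S_{(2,1)},S_{(1,1,1)})$ takes the values $(1,0,0)$, $(4,2,0)$ and $(10,8,1)$. Hence the three numbers
\begin{eqnarray*}
u_1&=&c_2^3-2c_2c_4+c_6,\\
u_2&=&4c_2^3+3c_2c_4-7c_6,\\
u_3&=&5c_2^3+12c_2c_4+16c_6
\end{eqnarray*}
are nonnegative. Formula (\ref{chi}) reads
$$\frac{10c_2^3-9c_2c_4+2c_6}{60480}=4,$$
which is equivalent to
$$69u_1+9u_2+u_3=33\cdot80640.$$
Solving for the Chern numbers, we find
$$33\,c_2^3=12u_1+4u_2+u_3,\qquad33\,c_2c_4=-9u_1+u_2+u_3,\qquad33\,c_6=3u_1-2u_2+u_3.$$
The point $(c_2^3,c_2c_4,c_6)$ therefore lies in the triangle with vertices
$$\frac{80640}{23}\,(4,-3,1),\qquad8960\,(4,1,-2),\qquad80640\,(1,1,1).$$
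Since $c_6=\chi_{top}(X)$ and $c_2^3$ is an integer, the theorem follows by reading off the first and last coordinates.
\cqfd

\end{document}
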